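# Unique Continuation Modulo Few Modes and Gel'fand's Inverse Problem on Alexandrov Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gel'fand's inverse problem asks whether the heat kernel on an open subset determines a space. We show that it does for every compact Alexandrov space of dimension $n\ge2$, equipped with its Hausdorff measure. Consequently, the problem is stable for closed manifolds with sectional curvature bounded below, diameter bounded above and volume bounded below. Our approach is to transfer interior sources between spaces with the same data. Locating them normally requires a unique continuation theorem that is not available on Alexandrov spaces. We prove that continuation holds modulo asymptotically few modes, and that this is enough. The argument also allows a set of eigenpairs of lower density zero to be missing from the data.

**Key words.** Boundary Control method, redatuming, Alexandrov spaces, unique continuation

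**AMS subject classifications.** 35R30, 53C23, 58J50

## 1. Introduction

We consider Gel'fand's inverse problem under a lower curvature bound. Let $X$ be a compact Alexandrov space of dimension $n\ge 2$, that is, a compact length space of Hausdorff dimension $n$ whose curvature is bounded below in the sense of triangle comparison. We allow $X$ to have a boundary. Let $m$ be its Hausdorff measure, let $H=-\Delta$ be the self-adjoint operator of the form $\int|\nabla u|^2dm$ on $W^{1,2}(X)$, and let $p_t$ be the kernel of $e^{-tH}$. We suppose that measurements are made on a nonempty open set $O\subset X$, and study the following problem:

> **(P)** *Given $p_t(x,y)$ for $t>0$ and $x,y\in O$, determine $X$.*

**Theorem 1.** *Let $X_1,X_2$ be compact Alexandrov spaces of dimension at least two, and let $\iota:O_1\to O_2$ be a bijection between nonempty open subsets. If $p^{(1)}_t(x,y)=p^{(2)}_t(\iota x,\iota y)$ for all $t>0$ and $x,y\in O_1$, then $\iota$ extends to an isometry of $X_1$ onto $X_2$.*

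The motivation for (P) comes from stability theory. For smooth manifolds, uniqueness follows from the Boundary Control (BC) method [7, 17]. To obtain stability in a geometric class by compactness, as in [6], one needs uniqueness for the Gromov–Hausdorff limits of that class. Under a lower sectional curvature bound these limits are Alexandrov spaces.

The BC method has been extended to Riemannian polyhedra [25], to conic singularities [20], and to limits under two-sided sectional curvature bounds [26]. The closest result that we know is due to Honda and Lu [18]. They solve (P) for compact $\mathrm{RCD}(K,N)$ spaces whose regular set carries a $C^1$ Riemannian structure, and deduce stability under two-sided Ricci bounds. These works apply Tataru's unique continuation theorem [32] on an open regular part of the space. An Alexandrov space need not have such a part, since its singular points can be dense [28].

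We obtain Theorem 1 from a result on incomplete data. Let $(\phi^{(j)}_i)_{i\ge1}$ be real orthonormal eigenbases on $X_j$, with eigenvalues $\lambda_i^{(j)}$.

**Theorem 2.** *Let $X_1,X_2$ be compact Alexandrov spaces of dimension $n\ge2$, and let $\iota:O_1\to O_2$ be a homeomorphism between nonempty open subsets. Suppose that $\sigma:I_1\to I_2$ is a bijection between sets of indices such that*
$$\lambda^{(2)}_{\sigma i}=\lambda^{(1)}_i,\qquad \phi^{(2)}_{\sigma i}\circ\iota=\phi^{(1)}_i\ \text{ on }O_1,\qquad i\in I_1 .$$
*Let $N(\mu)=\sum_{j=1}^2\#\{i\notin I_j:\lambda_i^{(j)}\le\mu^2\}$. If $\liminf_{\mu\to\infty}\mu^{-n}N(\mu)=0$, then $\iota$ extends to an isometry of $X_1$ onto $X_2$.*

To our knowledge, Theorem 2 is new even for smooth closed manifolds. Katchalov and Kurylev [22] allow finitely many missing boundary eigenpairs, and Feizmohammadi and Krupchyk [15] treat partial, unnormalized spectral data under geometric hypotheses.

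Our argument has a parallel in the redatuming procedure of de Hoop, Kepley and Oksanen [12]. That procedure rests on two facts. Inner products of interior states can be computed from the data, and unique continuation then allows sources and receivers to be moved into the interior. The first fact holds on any space. For the second we need to study the following problem:

> **(UC)** *Suppose that, near a point $q$, the heat flow of $f$ is as small as if $f$ were supported outside $B(q,T)$. Show that $f$ is small in $B(q,T)$.*

We do not solve (UC) for individual functions. Unique continuation is delicate under one-sided curvature bounds, and its strong form fails on some RCD spaces [13]. Instead, we solve (UC) on average over spaces of functions that have frequency $O(\mu)$ and dimension comparable to $\mu^n$. This is possible because so many orthonormal functions cannot concentrate on a set of small measure.

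The proof combines Gaussian weights, as in [14, 31], with complex analysis in time, as in [32], and with the growth of $k$-dimensional volumes, as in [10]. We give it in Section 2. In Section 3 we transfer the sources and prove Theorems 1 and 2. Section 4 contains the stability result and an example.

## 2. Unique Continuation Modulo Few Modes

In this section we first recall some analysis on Alexandrov spaces, then construct a weight function, and finally solve the averaged form of (UC).

### 2.1. Analysis on Alexandrov spaces

We write $d_q=d(q,\cdot)$, and $\|\cdot\|$ denotes the $L^2$ norm or the operator norm. The following geometric facts are from [9, 28]. Small balls satisfy $m(B(x,r))\asymp r^n$, geodesics do not branch, and $d_q^2$ is semiconcave. Almost every point is regular, meaning that its tangent cone is $\mathbb R^n$. For each $\eta>0$, a regular point has a neighborhood that is $(1+\eta)$-bi-Lipschitz to an open subset of $\mathbb R^n$. If $X$ has no boundary, then the other points form a set of Hausdorff dimension at most $n-2$.

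The space $(X,d,m)$ supports a Poincaré inequality and is $\mathrm{RCD}(K,n)$ for some $K$ [27, 30, 33]. By [21], for $t\le1$,
$$p_t(x,y)\le Ct^{-n/2}e^{-d(x,y)^2/5t},\qquad p_t(x,x)\ge C^{-1}t^{-n/2},\tag{2.1}$$
and Varadhan's formula $-4t\log p_t\to d^2$ holds as $t\to0$. For Borel sets $A,A'$ and $\operatorname{Re}\zeta>0$ we have the Davies–Gaffney estimate [11]
$$\|1_{A'}e^{-H/\zeta}1_A\|\le e^{-d(A,A')^2\operatorname{Re}\zeta/4}.\tag{2.2}$$
Let $J_s=(1+sH)^{-1}$. Integrating (2.1) and the gradient estimates for the heat flow [2] gives, for small $s>0$,
$$\operatorname{Lip}J_sf\le2\operatorname{Lip}f,\quad \operatorname{Lip}J_sf\le Cs^{-1/2}\|f\|_\infty,\quad \|J_sf-f\|_\infty\le Cs^{1/2}\operatorname{Lip}f.\tag{2.3}$$

We use the calculus of [16]. Every $f\in D(H)$ has a Hessian in $L^2$. For Lipschitz $f,g\in D(H)$, the function $\nabla f\cdot\nabla g$ lies in $W^{1,2}$ and the product rule holds. We set
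$$\mathrm{Test}=\{f\in D(H): f\text{ is Lipschitz},\ \Delta f\in W^{1,2}\cap L^\infty\}.$$
This class is dense in $W^{1,2}$, contains cut-off functions, and is closed under smooth functions of several variables, with the usual chain rule. It contains $J_sf$ when $f$ is Lipschitz. The localized Bochner inequality [8] gives, for $r\le1$,
$$\int_{B(x,r)}|\operatorname{Hess}f|^2\le C\int_{B(x,2r)}\big(|\Delta f|^2+r^{-2}|\nabla f|^2\big).\tag{2.4}$$

### 2.2. Smoothing a semiconvex weight

In this subsection $X$ has no boundary. We will smooth a semiconvex function so that its Hessian stays bounded below, up to an error that is small in $L^1$. We begin with frames in which to test the Hessian.

**Lemma 3.** *For each $\epsilon>0$ there are countably many balls $B_i=B(x_i,r_i)$ with $\sum r_i^{n-1}<\epsilon$, and finitely many $b_j\in\mathrm{Test}$, such that $\sum_j(\nabla b_j\cdot v)^2\ge|v|^2/2$ for all tangent vectors $v$, almost everywhere outside $\bigcup B_i$.*

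*Proof.* Let $\delta>0$ be small. Each regular point has a neighborhood in which every sufficiently small ball $B(x,4r)$ carries a harmonic splitting map [8]. After multiplying by a cut-off, this gives $b_1,\dots,b_n\in\mathrm{Test}$ such that $\gamma=\sum_{i,j}|\nabla b_i\cdot\nabla b_j-\delta_{ij}|$ satisfies
$$\int_{B(x,4r)}\big(\gamma+r^2|\nabla\gamma|^2\big)\le\delta r^n .$$
Let $y\in B(x,r)$ be a Lebesgue point of $\gamma$ such that $\int_{B(y,s)}|\nabla\gamma|^2\le\delta^{1/2}s^{n-1}/r$ for all $s\le2r$. Summing the Poincaré inequality over dyadic radii gives $\gamma(y)\le C\delta^{1/4}\le1/2$, so the required inequality holds at $y$. By the $5r$-covering lemma, the other Lebesgue points in $B(x,r)$ are covered by balls centered in $B(x,r)$ whose radii $s_i$ satisfy
$$\sum s_i^{n-1}\le C\delta^{1/2}r^{n-1}\le(r/2)^{n-1}.$$
We can repeat the construction on these balls, because all later centers stay in $B(x,2r)$.

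Now cover the non-regular points by open balls with $\sum r_i^{n-1}<\epsilon/3$. Cover the compact remainder by finitely many balls on which the construction can be iterated. At each generation, continue only with finitely many balls and set the rest aside, so that those set aside contribute less than $\epsilon/3$ in total. The sum over the active balls is at least halved at each generation. We stop when it is less than $\epsilon/3$. ∎

The next proof uses a change of measure as in [24], and a commutator estimate of the kind used in [5].

**Lemma 4.** *Let $h_0$ be Lipschitz, and suppose that $h_0''\ge-\kappa$ along unit speed geodesics, where $\kappa\ge0$. There is $L$ such that, for every $\epsilon>0$, there are $h\in\mathrm{Test}$ and a function $E\ge0$ with*
$$\operatorname{Lip}h\le L,\qquad \operatorname{Hess}h\ge-(\kappa+E),\qquad \|h-h_0\|_\infty+\|\nabla(h-h_0)\|+\|E\|_{L^1}\le\epsilon .$$

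*Proof.* For $b\in\mathrm{Test}$, write $\partial_b=\nabla b\cdot\nabla$. This operator maps $W^{1,2}$ to $L^2$. It also maps $L^2$ to $W^{-1,2}$, by $\langle\partial_bf,\psi\rangle=-\int f(\partial_b\psi+\psi\Delta b)$. We first show that
$$\partial_b^2h_0\ge\omega_b:=-\kappa|\nabla b|^2+\operatorname{Hess}b(\nabla b,\nabla h_0)\quad\text{in }W^{-1,2}.\tag{2.5}$$
For $t>0$, the measure $m_t=e^{-th_0}m$ gives an $\mathrm{RCD}(K-t\kappa,\infty)$ space [2, §6], with Laplacian $\Delta_t=\Delta-t\nabla h_0\cdot\nabla$. Its weak Bochner inequality [3], after integration by parts, reads
$$\int\Big(-\tfrac12\nabla\phi\cdot\nabla|\nabla b|^2+\Delta_tb\,(\phi\Delta_tb+\partial_b\phi)\Big)dm_t\ge(K-t\kappa)\int\phi|\nabla b|^2dm_t .$$
By approximation with the weighted heat flow, this holds for all Lipschitz $\phi\ge0$. Taking $\phi=e^{th_0}\psi$, dividing by $t$, and letting $t\to\infty$ gives (2.5).

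Next we commute $\partial_b$ with $J_s$. For Lipschitz $f\in D(H)$ and $\psi\in\mathrm{Test}$, the product rule gives
$$\langle[\partial_b,\Delta]f,\psi\rangle=\int\big(2\operatorname{Hess}b(\nabla f,\nabla\psi)+\psi\,\nabla f\cdot\nabla\Delta b\big).$$
Thus $\|[\partial_b,\Delta]f\|_{W^{-1,2}}\le C_b\operatorname{Lip}f$. For $u\in L^\infty$ we have $[\partial_b,J_s]u=sJ_s[\partial_b,\Delta]J_su$, and so
$$\|[\partial_b,J_s]u\|_{W^{1,2}}+s^{-1/2}\|[\partial_b,J_s]u\|\le C_b\operatorname{Lip}J_su .$$
By (2.3), it follows that
$$[\partial_b^2,J_s]h_0=\partial_b[\partial_b,J_s]h_0+[\partial_b,J_s]\partial_bh_0$$
is bounded in $L^2$ as $s\to0$. It tends to zero in $W^{-1,2}$, hence weakly in $L^2$.

We have $\operatorname{Hess}f(\nabla b,\nabla b)=\partial_b^2f-\operatorname{Hess}b(\nabla b,\nabla f)$, and $J_s$ preserves positivity. Therefore (2.5) yields
$$\operatorname{Hess}(J_sh_0)(\nabla b,\nabla b)\ge-\kappa|\nabla b|^2+e_s(b),$$
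where
$$e_s(b)=[\partial_b^2,J_s]h_0+(J_s-1)\omega_b+\operatorname{Hess}b(\nabla b,\nabla h_0-\nabla J_sh_0).$$
The error $e_s(b)$ is quadratic in $b$ and tends to zero weakly in $L^2$.

Let $\epsilon'>0$, and take $B_i$ and $b_j$ from Lemma 3 with $\epsilon'$ in place of $\epsilon$. Outside the balls, every tangent vector has the form $v=\sum c_j\nabla b_j$ with $|c|^2\le2|v|^2$. We apply Mazur's lemma to the finitely many coefficients of the quadratic form $c\mapsto e_s(\sum c_jb_j)$. This gives a convex combination $g$ of functions $J_sh_0$, with all $s$ as small as we wish, such that
$$\operatorname{Hess}g\ge-(\kappa+E_0),\qquad 0\le E_0\in L^2(X),\qquad\int_{X\setminus\bigcup B_i}E_0<\epsilon' .$$
The last inequality remains true if we keep only a sufficiently large finite set of the balls. Also, $\operatorname{Lip}g\le L_0:=1+2\operatorname{Lip}h_0$.

It remains to replace $g$ on these balls. Set
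$$\beta_i=g(x_i)+C_1r_i-2L_0J_{r_i^2}d_{x_i}.$$
By (2.3), there are $C_1,C_2$, independent of $\epsilon'$, such that $\beta_i\ge g+r_i$ on $B_i$ and $\beta_i\le g-r_i$ outside $C_2B_i$. Moreover, $\operatorname{Lip}\beta_i\le4L_0$ and $|\Delta\beta_i|\le C/r_i$. Hence (2.4) gives $\int_{C_2B_i}|\operatorname{Hess}\beta_i|\le Cr_i^{n-1}$.

Let $h=\mathcal M(g,\beta_1,\beta_2,\dots)$, where $\mathcal M$ is the maximum function convolved with an even mollifier of radius less than $\min r_i/2$. The function $\mathcal M$ is convex, and its partial derivatives are nonnegative with sum one. The derivative corresponding to $g$ vanishes on $\bigcup B_i$, and that corresponding to $\beta_i$ vanishes outside $C_2B_i$. Thus $\operatorname{Lip}h\le4L_0$, and $\operatorname{Hess}h\ge-(\kappa+E)$ with
$$E=1_{X\setminus\bigcup B_i}E_0+\sum_i1_{C_2B_i}|\operatorname{Hess}\beta_i|,\qquad\|E\|_{L^1}\le C\epsilon' .$$
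Finally, $|h-g|\le C\max r_i$, and $h=g$ outside a set of measure at most $C\sum r_i^n$. The claim follows by taking $\epsilon'$ small. ∎

### 2.3. Continuation for large families of functions

For a finite dimensional space $V\subset L^2(X)$ with orthonormal basis $(f_l)$, we write $\operatorname{tr}_Vu=\sum_l\int u|f_l|^2$.

**Lemma 5.** *Let $q\in X$ and $r,T,\theta,C_0>0$. Let $\mu$ run through a sequence tending to infinity, and let $V=V_\mu\subset D(H)$ have finite dimension $k\ge\theta\mu^n$. Suppose that*

*(a) $\|\nabla f\|\le C_0\mu\|f\|$ for all $f\in V$;*

*(b) $e^{\mu T^2\operatorname{Re}z/4}\,\big\|1_{B(q,r)}e^{-H/(\mu z)}|_V\big\|\to0$ locally uniformly in $\operatorname{Re}z>0$.*

*Then $\operatorname{tr}_V1_{B(q,T')}=o(k)$ for every $T'<T$.*

*Proof.* If $X$ has a boundary, we pass to its double, which is an Alexandrov space without boundary [29]. Even extension commutes with the heat flow and preserves the hypotheses. So we may assume that there is no boundary, and also that $r<T$.

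Let $\chi$ be smooth and nondecreasing, equal to a positive constant near zero, with $\chi(s)=s$ for $s\ge r/2$. The function
$$h_0=\tfrac14\big(T-\chi(d_q)\big)_+^2$$
is a nonincreasing $C^{1,1}$ function of $d_q^2$, so it is Lipschitz and semiconvex. We have $\max h_0<T^2/4$, and $W_0=h_0-|\nabla h_0|^2$ vanishes outside $B(q,r/2)$. Arguing by contradiction, we suppose that $\operatorname{tr}_Vh_0\ge\eta k$ for some $\eta>0$. We pass to subsequences freely.

*Step 1: a determinant with linear growth.* For bounded real $h$ and $\operatorname{Re}\zeta>0$, set
$$M_h(\zeta)=e^{\zeta h}e^{-H/\zeta}|_V,\qquad\Psi_h(\zeta)=\frac1{2k}\log\det(1+M_h^*M_h).$$
A Gram determinant of holomorphic vectors is the squared norm of their wedge product, so $\Psi_h$ is subharmonic. Moreover,
$$0\le\Psi_{h_0}\le1+\tfrac14T^2\operatorname{Re}\zeta,\qquad|\Psi_h-\Psi_{h_0}|\le\|h-h_0\|_\infty\operatorname{Re}\zeta.\tag{2.6}$$
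Thus $\mu^{-1}\Psi_{h_0}(\mu z)$ converges in $L^1_{\rm loc}$ to a subharmonic function $\varphi_\infty$ with $0\le\varphi_\infty\le T^2\operatorname{Re}z/4$.

We claim that $\varphi_\infty\not\equiv0$. Consider $\psi(z)=(2k\mu)^{-1}\log\det(M_{h_0}^*M_{h_0})(\mu z)$. This function is subharmonic and vanishes on the imaginary axis away from zero. Let $V'=e^{iH/(\mu y)}V$. Then
$$\partial_x\psi(x+iy)\big|_{x=0}\ge\frac1k\operatorname{tr}_{V'}h_0-\frac{C_0^2}{y^2}\ge\eta-\frac{2C_0\operatorname{Lip}h_0}{y}-\frac{C_0^2}{y^2}\ge\frac\eta2$$
for a large fixed $y>2$. Here we used (a) and the bound $|\partial_t\int h_0|u|^2|\le2\operatorname{Lip}h_0\,\|u\|\|\nabla u\|$ for $u=e^{itH}f$.

If $\varphi_\infty\equiv0$, then (2.6) and the submean inequality give $\psi\le o(1)$ uniformly on the half disk $|z-iy|\le1$. Comparison with the harmonic measure of its arc gives $\partial_x\psi(iy)\le o(1)$. This contradiction proves the claim.

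Hence $a=\sup\varphi_\infty(z)/\operatorname{Re}z$ is positive. By the Ahlfors–Heins theorem [1], $\varphi_\infty(Rz)/R\to a\operatorname{Re}z$ as $R\to\infty$ along almost every ray, and therefore in $L^1_{\rm loc}$.

*Step 2: rescaling.* Take $h$ and $E$ from Lemma 4, and put $\Theta=1+|\operatorname{Hess}h|+|\nabla\Delta h|$. We let $\epsilon=\epsilon(\mu)\to0$ so slowly that $\|\Theta\|+\|\Delta h\|_\infty\le\mu^{1/4}$. Then we set $\nu=R\mu$, where $R=R(\mu)\to\infty$ so slowly that (b) holds with $\nu$ in place of $\mu$, and
$$\nu^n\big(\epsilon+\nu^{-1}\|\Theta\|^2\big)=o(k),\qquad\varphi(z):=\nu^{-1}\Psi_h(\nu z)\to a\operatorname{Re}z\ \text{ in }L^1_{\rm loc}.\tag{2.7}$$
As the functions $\varphi$ are subharmonic, $\Delta\varphi\to0$ and $2\partial_z\varphi\to a$ in $L^1_{\rm loc}$ [19, §4.1]. We may assume that the second limit also holds almost everywhere. From now on, constants are independent of $\mu$ and locally uniform in $z$.

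Write $z=\varrho e^{i\vartheta}$ and $\tau=\nu\varrho$, and define
$$S_0=\tau^{-2}H,\qquad D=\tau^{-1}(2\nabla h\cdot\nabla+\Delta h),\qquad W=h-|\nabla h|^2 .$$
The operator $D$ is antisymmetric, and $|W|\le C_3$ with $C_3$ independent of $\mu$ and $z$. We extend these operators by zero to $L^2(X)\oplus V$. Since $e^{\zeta h}He^{-\zeta h}=H+\zeta\tau D-\zeta^2|\nabla h|^2$, the map $Mf=(M_h(\nu z)f,f)$ satisfies $\partial_\varrho M=\nu GM$, where
$$G=e^{-i\vartheta}S_0+D+e^{i\vartheta}W=S\cos\vartheta+A,$$
$$S=S_0+W,\qquad A=D-i\sin\vartheta\,(S_0-W).$$

Let $\Pi$ be the orthogonal projection onto the range of $M$. This range lies in $D(H)\oplus V$. We write $\langle B\rangle=k^{-1}\operatorname{tr}(\Pi B\Pi)$. Differentiating $\log\det M^*M$ and $\Pi=M(M^*M)^{-1}M^*$ gives
$$2e^{i\vartheta}\partial_z\varphi=\langle G\rangle,\qquad\Delta\varphi=\frac{2\nu}k\|\Pi^\perp G\Pi\|_{HS}^2,\tag{2.8}$$
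$$\partial_\varrho\langle e^{-S}\rangle=\langle\partial_\varrho e^{-S}\rangle+\frac\nu k\,\mathcal I,\qquad\mathcal I=2\operatorname{Re}\operatorname{tr}(\Pi e^{-S}\Pi^\perp G\Pi).\tag{2.9}$$
We will show that the first term in (2.9) is asymptotically at least $c/\varrho$ in a sector, and that the second tends to zero. This will contradict the bound $0\le\langle e^{-S}\rangle\le e^{C_3}$.

*Step 3: the first term.* Fix $z$ such that $\pi/6\le\vartheta\le\pi/3$ and $\langle G\rangle\to ae^{i\vartheta}$. Taking real parts gives $\langle S\rangle\to a$, so $\langle S_0\rangle$ is bounded.

We first remove $W$. By (b) and $h\le T^2/4$, we have $\|1_{B(q,r)}\Pi\|\to0$. Together with (2.1), this gives $\|W_0e^{-tS_0}\Pi\|\to0$ for each $t>0$. Also,
$$\|(W-W_0)e^{-tS_0}\|_{HS}^2\le C_t\nu^n\epsilon^2=o(k).$$
Hence
$$\|We^{-tS_0}\Pi\|_{HS}^2=o(k),\qquad t>0.\tag{2.10}$$
Since $\|(1-e^{-tS_0})\Pi\|^2_{HS}\le tk\langle S_0\rangle$, it follows that $\langle W\rangle\to0$. Therefore
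$$\langle S_0\rangle\to a,\qquad\langle D\rangle\to2ia\sin\vartheta .$$

Let $P=1_{(\delta,\infty)}(S_0)$. We have $\|Dw\|\le2L\|S_0^{1/2}w\|+o(1)\|w\|$ and $(Dw,w)=(Dw,Pw)-(w,D(1-P)w)$. Thus
$$a-o(1)\le|\langle D\rangle|\le2L\big(\langle S_0\rangle^{1/2}\langle P\rangle^{1/2}+\delta^{1/2}\big)+o(1).$$
With $\delta=a^2/(16L^2)$, we obtain $\liminf\langle P\rangle\ge a/(16L^2)$. By Markov's inequality, the spectrum above $32L^2$ accounts for at most half of this amount. Hence $\liminf\langle S_0e^{-S_0}\rangle\ge c$, where $c>0$ depends only on $a$ and $L$.

Keeping $\Pi$ fixed, consider the function $u\mapsto\langle e^{-uS_0-W}-e^{-uS_0}\rangle$. It is holomorphic and uniformly bounded in $\operatorname{Re}u>0$. By Duhamel's formula and (2.10), it tends to zero for real $u$. Vitali's theorem shows that its derivative at $u=1$ tends to zero. As $\varrho\partial_\varrho S=-2S_0$, we conclude that
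$$\liminf\,\langle\partial_\varrho e^{-S}\rangle\ge2c/\varrho.\tag{2.11}$$
Cauchy's estimate in $u$ also gives $\|\partial_\varrho e^{-S}\|\le C/\varrho$ for all $z$.

*Step 4: a commutator estimate.* For a function $u$, write $[u]^2=|u|^2+\tau^{-2}|\nabla u|^2$. For a vector in $L^2\oplus V$, this refers to its first component. If $t\in\{1/4,1/2\}$ and $(w_l)$ is any orthonormal system, then
$$\int[e^{-tS}w_l]^2\le C,\qquad\sum_l[e^{-tS}w_l]^2\le C\nu^n\quad\text{a.e.}\tag{2.12}$$
The first bound follows from the spectral theorem. For the second, note that $e^{-tS}$ is dominated by $e^{tC_3}e^{-tS_0}$. So it maps $L^2$ to $L^\infty$ with norm at most $C\nu^{n/2}$, and the same holds for
$$(1+S_0)e^{-tS}=e^{-tS/2}(1+S)e^{-tS/2}-We^{-tS}.$$
By (2.3), it also holds for $\tau^{-1}\nabla e^{-tS}$. Bessel's inequality now gives (2.12).

Let $\mathcal C(u,v)=(Au,Sv)+(Su,Av)$ be the form of $[S,A]$. For Lipschitz $u\in D(H)$, put $\xi=\tau^{-1}\nabla u$, $Y=u\nabla h$ and $Q=\operatorname{Hess}h$. Integration by parts and the formula $\nabla W=\nabla h-2Q\nabla h$ give
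$$\begin{aligned}\tau\,\mathcal C(u,u)={}&4\int\big(Q(\xi,\bar\xi)+Q(Y,\bar Y)+2\sin\vartheta\operatorname{Im}Q(Y,\bar\xi)\big)\\&-\int\big(2|Y|^2+4\sin\vartheta\operatorname{Im}(Y\cdot\bar\xi)\big)+\frac2\tau\operatorname{Re}\int u\,\nabla\Delta h\cdot\bar\xi .\end{aligned}$$
The first integrand is linear in $Q$ and nonnegative when $Q\ge0$. Since $Q\ge-(\kappa+E)$, we obtain
$$\mathcal C(u,u)\ge-\frac C\nu\int\Big(1+E+\frac\Theta\nu\Big)[u]^2,\qquad|\mathcal C(u,v)|\le\frac C\nu\int\Theta\,[u][v].\tag{2.13}$$

*Step 5: the second term.* Let $(e_i)$ be an orthonormal eigenbasis of $S$, with eigenvalues $s_i\ge-C_3$. We take matrix entries in this basis and set
$$\ell_{ij}=\int_0^1e^{-ts_i-(1-t)s_j}dt,\qquad\mathcal E=\sum_{i,j}|\Pi_{ij}|^2(s_i-s_j)^2\ell_{ij}<\infty .$$
If $s_i\le s_j$, then $\ell_{ij}\le Ce^{-s_i/2}/(1+C_3+s_j)$. The second estimate in (2.13) gives, by duality,
$$\sum_j\frac{|\mathcal C_{ij}|^2}{1+C_3+s_j}\le\frac C{\nu^2}\int\Theta^2[e_i]^2 .$$
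Hence, by (2.12) with $t=1/4$ and by (2.7),
$$\sum_{i,j}\ell_{ij}|\mathcal C_{ij}|^2\le C\nu^{n-2}\|\Theta\|^2\le Ck/\nu.\tag{2.14}$$

We now expand $\mathcal I$ using $G=S\cos\vartheta+A$. We have $e^{-s_i}-e^{-s_j}=-(s_i-s_j)\ell_{ij}$ and $\mathcal C_{ij}=(s_i-s_j)A_{ij}$. Also, $\operatorname{tr}(\Pi e^{-S}\Pi A\Pi)$ is purely imaginary. Therefore
$$-\mathcal I=\mathcal E\cos\vartheta+\sum_{i,j}\Pi_{ji}\ell_{ij}\mathcal C_{ij},\tag{2.15}$$
where the sum converges absolutely by (2.14). Observe that
$$0\le\ell_{ij}-e^{-(s_i+s_j)/2}\le|s_i-s_j|\,\ell_{ij}.$$
So, by (2.14), replacing $\ell_{ij}$ with $e^{-(s_i+s_j)/2}$ changes the sum by at most $C(\mathcal Ek/\nu)^{1/2}$. Let $(w_l)$ be an orthonormal basis of the range of $\Pi$. By (2.13), (2.12) and (2.7), the modified sum is
$$\sum_{l=1}^k\mathcal C(e^{-S/2}w_l,e^{-S/2}w_l)\ge-\frac C\nu\Big(k+\nu^n\|E+\Theta/\nu\|_{L^1}\Big)\ge-\frac{Ck}\nu .$$

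On the other hand, $\|\Pi^\perp e^{-S}\Pi\|_{HS}^2=\frac12\sum|\Pi_{ij}|^2(s_i-s_j)^2\ell_{ij}^2\le C\mathcal E$. By (2.8),
$$|\mathcal I|\le C(\mathcal Ek\Delta\varphi/\nu)^{1/2}.$$
Inserting these bounds into (2.15) gives $\mathcal E\le C(1+\Delta\varphi)k/\nu$. Consequently,
$$\frac\nu k|\mathcal I|\le C\big((1+\Delta\varphi)\Delta\varphi\big)^{1/2}\to0\quad\text{in }L^1_{\rm loc}.$$

Finally, we integrate (2.9) over $1\le\varrho\le\varrho_1$ and average over $\pi/6\le\vartheta\le\pi/3$. Fatou's lemma and (2.11) give $2c\log\varrho_1\le e^{C_3}$ for every $\varrho_1>1$. This is a contradiction. ∎

**Lemma 6.** *Let $O\subset X$ be open and nonempty. The eigenfunctions that vanish on $O$ and have eigenvalue at most $\mu^2$ span a space of dimension $o(\mu^n)$.*

*Proof.* Otherwise, along a sequence, these spaces satisfy the hypotheses of Lemma 5 for a ball in $O$ and every $T$. Taking $T'>\operatorname{diam}X$ gives $k=o(k)$. ∎

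## 3. Transferring Sources

In this section we prove Theorems 1 and 2. We first transfer interior sources from $X_1$ to $X_2$ and use Lemma 5 to locate them. We then show that the resulting map of points is an isometry.

### 3.1. The transfer operator

We begin by reducing Theorem 1 to Theorem 2. Under the hypotheses of Theorem 1, Varadhan's formula shows that $\iota$ preserves distances. In particular, it is a homeomorphism and the dimensions agree.

By uniqueness of Dirichlet series, the kernels $E^{(j)}_\lambda$ of the eigenprojections agree on the measurement sets. The identity
$$\big(E_\lambda(x,\cdot),E_\lambda(x',\cdot)\big)_{L^2(X)}=E_\lambda(x,x')$$
plays the role that the Blagoveščenskiĭ identity has in [12]. It shows that $E^{(1)}_\lambda(x,\cdot)\mapsto E_\lambda^{(2)}(\iota x,\cdot)$, for $x\in O_1$, extends to an isometry between the linear spans, and that this isometry preserves values on the measurement sets. The orthogonal complement of each span in its eigenspace consists of the eigenfunctions that vanish on $O_j$. We choose eigenbases adapted to these splittings. Lemma 6 then gives $N(\mu)=o(\mu^n)$.

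From now on we assume the hypotheses of Theorem 2. Let $U:L^2(X_1)\to L^2(X_2)$ be the partial isometry that sends $\phi^{(1)}_i$ to $\phi^{(2)}_{\sigma i}$ for $i\in I_1$, and to zero otherwise. We can choose sequences $\mu\to\infty$ and $\Lambda=\Lambda(\mu)\to\infty$ with $N(\Lambda\mu)=o(\mu^n)$. Let $Z(y,x)$ be the kernel of $Z=Ue^{-H_1/\mu^2}$, and define measures on $X_1\times X_2$ by
$$d\pi_\mu=\mu^{-n}Z(y,x)^2\,dm_1(x)\,dm_2(y).$$
The density of the $j$th marginal differs in $L^1$ from $\mu^{-n}p^{(j)}_{2/\mu^2}(x,x)$ by at most
$$\mu^{-n}\big(N(\Lambda\mu)+e^{-\Lambda^2}\operatorname{tr}e^{-H_j/\mu^2}\big)=o(1).$$
By (2.1), a subsequence converges weakly to a measure $\pi$ whose marginals are bounded above and below by positive multiples of $m_1$ and $m_2$.

### 3.2. Moving sources

The measure $\pi$ records where $U$ sends sources located at a given point. We now show that the transfer preserves distances to the measurement set.

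**Lemma 7.** *If $(x,y)\in\operatorname{supp}\pi$ and $q\in O_1$, then $d_1(x,q)=d_2(y,\iota q)$.*

*Proof.* By symmetry, it suffices to exclude the inequalities
$$d_2(y,\iota q)<T'<T<T''<d_1(x,q).$$
Suppose that they hold. Choose open balls $A_1\ni x$ and $A_2\ni y$, and $r>0$, such that $A_2\subset B(\iota q,T')$, $B(q,2r)\subset O_1$ and $d_1(A_1,B(q,2r))\ge T''$.

The singular values of $1_{A_2}Z1_{A_1}$ are at most one. Their sum is at most $\operatorname{tr}e^{-H_1/\mu^2}\le C\mu^n$. The sum of their squares is $\mu^n\pi_\mu(A_1\times A_2)\ge c\mu^n$. Hence at least $c\mu^n/2$ of them are at least $\eta=c/(2C)$.

In the span of the corresponding right singular vectors, let $V_0$ be the subspace orthogonal to the unmatched eigenfunctions with eigenvalue at most $\Lambda^2\mu^2$. Then $V_0\subset L^2(A_1)$, and $\dim V_0\ge c\mu^n/4$ for large $\mu$. For $f\in V_0$ and $g=Zf$,
$$\eta\|f\|\le\|1_{A_2}g\|\le\|g\|\le\|f\|,\qquad\|\nabla g\|\le\mu\|f\|.\tag{3.1}$$
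Thus $V=ZV_0$ has the same dimension as $V_0$ and satisfies hypothesis (a) of Lemma 5.

To check (b), let $f'$ be the projection of $f$ onto the unmatched eigenfunctions. For $x'\in O_1$, the matching of the data gives
$$\big(e^{-H_2/(\mu z)}g\big)(\iota x')=\big(e^{-H_1/\mu^2}e^{-H_1/(\mu z)}(f-f')\big)(x').$$
The function $f'$ has spectrum above $\Lambda^2\mu^2$. By (2.1) and (2.2), for $x'\in B(q,r)$ the right-hand side is bounded by
$$C\mu^{n/2}\Big(e^{-\mu (T'')^2\operatorname{Re}z/4}+e^{-c'\mu^2}+e^{-\Lambda^2\mu\operatorname{Re}(1/z)}\Big)\|f\|.$$
Since $T''>T$ and $\Lambda\to\infty$, hypothesis (b) holds on a ball around $\iota q$. Lemma 5 gives $\operatorname{tr}_V1_{A_2}=o(\dim V)$. But (3.1) gives $\operatorname{tr}_V1_{A_2}\ge\eta^2\dim V$, which is a contradiction. ∎

### 3.3. Recovering the metric

Recovering a smooth manifold from distance functions is a standard step in the BC method [23]. We give a version that uses only tangent cones.

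*Proof of Theorem 2.* First, the function $d(x,\cdot)|_O$ determines $x$. Indeed, suppose that $x'$ gives the same function. Take $q\in O\setminus\{x\}$ and an interior point $q'\in O$ of a shortest path from $q$ to $x$. Then $d(q,x')=d(q,q')+d(q',x')$ and $d(q,x')=d(q,x)$. As geodesics do not branch, $x'=x$.

The compact set $\operatorname{supp}\pi$ projects onto both factors. By Lemma 7, it is therefore the graph of a homeomorphism $\Phi:X_1\to X_2$ satisfying
$$d_2(\Phi x,\iota q)=d_1(x,q),\qquad x\in X_1,\ q\in O_1.\tag{3.2}$$
Taking $x=q$ shows that $\Phi$ extends $\iota$. The bounds on the marginals show that $\Phi$ and $\Phi^{-1}$ preserve null sets.

Fix $x\in X_1$ and let $y=\Phi x$. For almost every $q\in O_1$, the shortest paths from $x$ to $q$ and from $y$ to $\iota q$ are unique [28]. Denote their initial directions by $\xi_q\in\Sigma_x$ and $\xi_q'\in\Sigma_y$. By triangle comparison, $\iota q$ is a Lipschitz function of $(\xi'_q,d_2(y,\iota q))$. So the directions $\xi_q'$ form a set of positive outer $(n-1)$-dimensional measure.

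Let $x_i\to x$, and suppose that directions from $x$ to $x_i$ and from $y$ to $\Phi x_i$ converge to $v$ and $w$. The first variation formula [28] and (3.2) give
$$d_2(y,\Phi x_i)\big(\cos\angle(\xi_q',w)+o(1)\big)=d_1(x,x_i)\big(\cos\angle(\xi_q,v)+o(1)\big).\tag{3.3}$$
If $d_2(y,\Phi x_i)/d_1(x,x_i)\to\infty$, then all $\xi'_q$ lie on the sphere of radius $\pi/2$ around $w$ in $\Sigma_y$. That sphere has measure zero, so this is impossible. Thus the pointwise Lipschitz constant $\operatorname{lip}\Phi(x)$ is finite at every $x$.

For almost every $x$, both $x$ and $y$ are regular. In this case, (3.3) assigns to each $v\in\mathbb R^n$ a vector $\mathcal Lv\in\mathbb R^n$ such that $\xi'_q\cdot\mathcal Lv=\xi_q\cdot v$ for almost every $q$. Since the $\xi_q'$ span $\mathbb R^n$, the map $\mathcal L$ is well defined and linear, and $\mathcal L^*\xi'_q=\xi_q$. The quadratic form $|\mathcal L^*\xi|^2-|\xi|^2$ vanishes on a subset of the unit sphere of positive measure, so $\mathcal L$ is orthogonal. Hence $\operatorname{lip}\Phi=1$ outside a null set $\mathcal N$.

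Fix $x_0\in X_1$, and let $\gamma_x:[0,1]\to X_1$ be the shortest path from $x_0$ to $x$, which is unique for almost every $x$. Triangle comparison gives $d_1(\gamma_x(t),\gamma_{x'}(t))\ge ct\,d_1(x,x')$. By Fubini's theorem, for almost every $x$ we have $\gamma_x(t)\notin\mathcal N$ for almost every $t$.

For such $x$, consider $u(t)=d_2(\Phi x_0,\Phi\gamma_x(t))$. This function is continuous, its pointwise Lipschitz constant is finite everywhere, and that constant is at most $d_1(x_0,x)$ almost everywhere. The exceptional times therefore have a null image, and the image of $u$ has length at most $d_1(x_0,x)$. So $d_2(\Phi x_0,\Phi x)\le d_1(x_0,x)$. By continuity this holds for all $x$, and by symmetry $\Phi$ is an isometry. ∎

## 4. Stability and an Example

### 4.1. Stability under a lower sectional curvature bound

Let $\mathcal A(n,d_0,v_0)$ be the class of compact $n$-dimensional Alexandrov spaces with curvature at least $-1$, diameter at most $d_0$ and volume at least $v_0>0$. It contains all closed Riemannian manifolds satisfying these bounds. A *correspondence* between two sets is a subset of their product that projects onto both.

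**Corollary 8.** *Let $n\ge2$. For all $r,\epsilon>0$ there is $\delta=\delta(n,d_0,v_0,r,\epsilon)>0$ with the following property. Let $X_1,X_2\in\mathcal A(n,d_0,v_0)$, and let $\mathcal R$ be a correspondence between balls of radius $r$ in $X_1$ and $X_2$. If*
$$|p_t^{(1)}(x,x')-p^{(2)}_t(y,y')|\le\delta,\qquad(x,y),(x',y')\in\mathcal R,\quad1\le t\le2,$$
*then $d_{GH}(X_1,X_2)<\epsilon$.*

*Proof.* Take a sequence of counterexamples with $\delta\to0$. The class is compact in the Gromov–Hausdorff topology. Along convergent sequences, the Hausdorff measures converge [9], and so do the heat kernels at converging points [4]. We obtain two non-isometric limit spaces and a correspondence between closed balls, under which the heat kernels agree for $1\le t\le2$. By analyticity they agree for all $t>0$.

By Varadhan's formula, the correspondence is the graph of an isometry between the closed balls. The open balls are dense in the closed ones, so this isometry restricts to a bijection between nonempty open subsets of the two spaces. This contradicts Theorem 1. ∎

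The argument does not give an explicit modulus of continuity, and it does not cover collapsing sequences, whose limit measures need not be Hausdorff measures.

### 4.2. Half of the eigenpairs is not enough

The flat tori $\mathbb R^2/(2\mathbb Z\times3\mathbb Z)$ and $\mathbb R^2/(\mathbb Z\times6\mathbb Z)$ are not isometric, but both are double covers of $\mathbb R^2/(\mathbb Z\times3\mathbb Z)$. Pull back an orthonormal eigenbasis of the base and divide it by $\sqrt2$. This gives orthonormal systems of eigenfunctions on the two covers that agree on a small disk. By Weyl's law, they make up half of each eigenbasis. Thus, in Theorem 2, unmatched sets of density zero cannot be replaced by unmatched sets of density one half.
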